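# Triangulations of the $d$-torus: a counterexample to Lutz's conjecture and an exponential lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kühnel and Lassmann triangulated the $d$-torus with $2^{d+1}-1$ vertices, and Lutz conjectured that this is minimal. We disprove the conjecture in every dimension $d\ge24$, and show that it fails by an exponential factor. We also prove that every triangulation of the $d$-torus has at least $2^{d/2}$ vertices. The best previous lower bound was $\exp(\Omega(\sqrt d))$.

## 1. Introduction

Let $v(d)$ be the least number of vertices of a simplicial complex homeomorphic to $T^d=\mathbb R^d/\mathbb Z^d$.

**Previous results.** In 1988 Kühnel and Lassmann [KL] proved that $v(d)\le 2^{d+1}-1$, and this has remained the best upper bound. Lutz [Lu, Conjecture 21] conjectured that equality holds. This is classical for $d=2$, and Lee, Lim and Nevo [LLN] recently proved it for $d=3$. They also conjectured that every simplicial complex with the cohomology ring of $T^d$ has at least $2^{d+1}-1$ vertices [LLN, §4].

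The cup-length estimate of Arnoux and Marin [AM] gives $v(d)\ge\binom{d+2}{2}$. Frick, Hosseini, Myzelev, Narnapatti and Vasileuski [F+] recently improved this to $\exp(\Omega(\sqrt d))$. For $\mathbb{RP}^d$, which Adiprasito, Avvakumov and Karasev [AAK] first triangulated with subexponentially many vertices, the true order is $\exp(\Theta(\sqrt d))$ [F+]. These results left open whether the torus needs exponentially many vertices.

**New results.**

**Theorem 1.** For every $d\ge 24$ we have $v(d)<2^{d+1}-1$. For every $d\ge1$,
$$v(d)<22\cdot 1023^{d/10}.$$
The triangulations giving these bounds are combinatorial manifolds with a vertex-transitive cyclic symmetry.

Thus the conjectures of Lutz and of Lee, Lim and Nevo are both false.

**Theorem 2.** Let $K$ be a finite simplicial complex with classes $a_1,\dots,a_d\in H^1(K;\mathbb Q)$ whose cup product is nonzero. Then some vertex of $K$ has at least $2^{d/2}-1$ neighbours. In particular, $v(d)\ge 2^{d/2}$.

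A product of complexes can be triangulated without new vertices, so $v(d+e)\le v(d)v(e)$. By Fekete's lemma the following limit exists, and the two theorems give
$$\sqrt2\ \le\ \lim_{d\to\infty}v(d)^{1/d}\ \le\ 1023^{1/10}\ <\ 2 .$$
We do not determine the limit, and we do not decide Lutz's conjecture for $4\le d\le23$.

**Method.** The Kühnel–Lassmann torus is a quotient of the alcove triangulation of type $A$. Lam and Postnikov [LP, Theorems 2.7 and 3.1] showed that alcove triangulations are described by sorting: the faces are the collections whose members interleave pairwise. We apply this description fibre by fibre over an arbitrary periodic triangulation (Lemma 5). This adds a dimension while giving exact control of the edges.

We start with a periodic triangulation of $\mathbb R^5$ whose edges miss one nonzero residue class modulo $2$. Five sorting steps move the missing class to a corner of a box of $4^5$ digit strings. A box with a corner removed still tiles, as in Stein's notched cube [St], and this replaces $1024$ by $1023$.

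The proof of Theorem 2 is independent. It combines Kakutani's fixed point theorem with the conditional quantile transform of Rosenblatt [Ro] and with the transport estimate in Rioul's proof of the entropy power inequality [Ri].

## 2. Lattice triangulations and sorting

A *lattice triangulation* of rank $d$ is a simplicial complex $X$ such that:

- its vertex set is a free abelian group $L$ of rank $d$, and $X$ is invariant under translations;
- there is a PL homeomorphism $|X|\to L\otimes\mathbb R$ commuting with translations by $L$.

The simplices need not be straight in $L\otimes\mathbb R$. We always equip $L$ with a translation-invariant total order $\prec$, and we order products lexicographically. Put
$$A(X)=\{0\}\cup\{a\succ0:\ \{0,a\}\in X\}.$$
The closed star of $0$ has vertex set $A(X)\cup-A(X)$.

A *code of height $b$* for $X$ is a homomorphism $\psi:L\to\mathbb Z$ that maps $A(X)$ injectively into $\{0,\dots,b\}$.

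**Lemma 3.** If a lattice triangulation of rank $d\ge 1$ has a code of height $b$, then $T^d$ has a combinatorial triangulation with at most $2b+1$ vertices and a vertex-transitive cyclic symmetry.

*Proof.* Let $\Lambda$ be the kernel of $\psi$ modulo $2b+1$. Then $|X|/\Lambda$ is PL homeomorphic to $T^d$. Its cells are the orbits of simplices, and its vertices form the cyclic group $L/\Lambda$.

The code maps $A(X)\cup-A(X)$ injectively into $[-b,b]$. Hence the vertices of any closed vertex star are distinct modulo $\Lambda$. In particular, each cell of the quotient has distinct vertices. If two simplices have the same vertices modulo $\Lambda$, translate one by an element of $\Lambda$ so that they share a vertex. They then lie in one closed star, so they coincide. Thus the quotient is a simplicial complex. ∎

**Lemma 4.** If $X$ and $Y$ are lattice triangulations, the product of their lattices carries a lattice triangulation $X\times Y$ with $A(X\times Y)=A(X)\times A(Y)$.

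*Proof.* Take the standard staircase triangulation of $|X|\times|Y|$. Its faces are the chains in the coordinatewise order whose two projections are faces. ∎

For example, triangulate $\mathbb R$ with vertex set $\mathbb Z$. The $j$-th power is the alcove triangulation, with $A=\{0,1\}^j$. It has the code $\sum_i2^{i-1}x_i$, of height $2^j-1$, and Lemma 3 recovers the Kühnel–Lassmann bound.

**Lemma 5 (sorting).** Let $X$ be a lattice triangulation on $L$, and let $\chi:L\to\mathbb Z/2$ be a homomorphism. Then
$$L'=\{(x,t)\in L\times\mathbb Z:\ t\equiv\chi(x)\pmod 2\}$$
carries a lattice triangulation $X'$ with
$$A(X')=\{(a,t)\in L':\ a\in A(X),\ t\in\{-1,0,1,2\}\}.$$

*Proof.* Sort $L'$ by height: write $(x,t)<(x',t')$ if $t<t'$, or if $t=t'$ and $x\succ x'$. This auxiliary order is translation-invariant. (The set $A(X')$ still refers to the lexicographic order.) Declare a finite nonempty set $S\subset L'$ to be a face if it projects to a face of $X$ and
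$$\max S\le \min S+(0,2).\tag{1}$$

Let $\sigma$ be a $k$-simplex of $X$, and list the points of $L'$ over its vertices as $\cdots<q_0<q_1<\cdots$. Then $q_{j+k+1}=q_j+(0,2)$, and any $k+1$ consecutive points lie over distinct vertices. Let $s_j$ be the affine function on $\sigma$ whose graph contains $q_j,\dots,q_{j+k}$. The difference $s_{j+1}-s_j$ is twice the barycentric coordinate of the vertex below $q_j$, and $s_{j+k+1}=s_j+2$.

On $\sigma\times\mathbb R$ use the coordinates
$$z_i=(s_i-s_0)/2\quad(0\le i\le k),\qquad z_{k+1}=(t-s_0)/2 .$$
They identify $\sigma\times\mathbb R$ with the alcoved polyhedron $\{0=z_0\le z_1\le\dots\le z_k\le1\}$. The graphs of the $s_j$ become the hyperplanes $z_{k+1}-z_i\in\mathbb Z$. The alcoves are therefore the regions $s_j\le t\le s_{j+1}$, which are the simplices $[q_j,\dots,q_{j+k+1}]$. Their faces are exactly the sets over $\sigma$ that satisfy (1).

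Condition (1) does not depend on $\sigma$, so these triangulations fit together. They form an $L'$-invariant triangulation of $|X|\times\mathbb R\cong L'\otimes\mathbb R$.

If $a\in A(X)\setminus\{0\}$, a point $(a,t)\in L'$ is adjacent to the origin exactly when $(0,-2)<(a,t)<(0,2)$. By the rule for ties, this means $-2<t\le2$. The neighbours of the origin over $a=0$ are $(0,\pm2)$. This gives the formula for $A(X')$. ∎

## 3. A missing edge class in dimension five

Let $D_5=\{x\in\mathbb Z^5:\sum x_i\text{ is even}\}$. Let $e_1,\dots,e_5$ be the standard basis, and put $w=(1,1,1,1,1)$. Define
$$E=\{e_i\pm e_j:\ 1\le i<j\le5\}\ \cup\ \{w\pm e_i:\ 1\le i\le 5\}.$$

These $30$ vectors lie in distinct nonzero classes modulo $2D_5$. Indeed, the $15$ displayed pairs have distinct nonzero reductions modulo $2\mathbb Z^5$, and the two members of a pair differ by some $2e_k\notin2D_5$. The one nonzero class of $D_5/2D_5$ that $E$ misses is the class of $2e_1$.

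**Proposition 6.** There is a lattice triangulation $X_5$ on $D_5$ all of whose edge vectors lie in $E\cup-E$.

Non-Delaunay periodic triangulations of $\mathbb R^5$ by straight simplices were studied in [DG]. Step 2 below leaves that setting.

*Proof.* We use the vertex set $V=e_1+D_5$, the integer points with odd coordinate sum, and translate back at the end. Call an integer point even or odd according to its coordinate sum.

Start with the Delaunay tessellation of $V$ (see [CS]), obtained by cutting the even corners off all unit cubes. Its cells are

- the cross-polytopes $c+Q$ for $c\in D_5$, where $Q=\operatorname{conv}\{\pm e_1,\dots,\pm e_5\}$;
- the half-cubes $H_z=\operatorname{conv}\big(V\cap(z+[0,1]^5)\big)$ for $z\in\mathbb Z^5$.

Its edge vectors are $\pm e_i\pm e_j$. A half-cube has $16$ simplex facets, each shared with a translate of $Q$. Its other $10$ facets are $4$-dimensional cross-polytopes, one in each facet of the cube.

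**Step 1: triangulating the union of the half-cubes.** Define the *apex* of $H_z$ to be $z$ if $z$ is odd, and $z+w$ if $z$ is even. Subdivide $H_z$ into the pyramids from its apex over the facets not containing the apex.

Let $F$ be the common facet of $H_z$ and $H_{z-e_i}$. There are two cases.

- If $z$ is odd, the two apexes are $z$ and $z+w-e_i$. They are opposite vertices of $F$. Both subdivisions therefore induce the same triangulation of $F$, the one around this diagonal.
- If $z$ is even, the two apexes are $z+w$ and $z-e_i$. They lie on opposite sides of $F$, and their midpoint is the centre of $F$. The two pyramids over $F$ form a bipyramid. Triangulate it as the join of $\partial F$ with the segment $[z-e_i,z+w]$. This does not change its boundary.

We obtain a $D_5$-invariant face-to-face tessellation $\Sigma$ whose cells are simplices and translates of $Q$. The new edges have vectors $\pm(w-e_i)$, from the pyramids, and $\pm(w+e_i)$, from the bipyramids. So all edge vectors of $\Sigma$ lie in $E\cup-E$.

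**Step 2: removing the translates of $Q$ without adding edges.** Call the vertices $-e_i$ of $Q$ *negative*. Let $B\subset\partial Q$ be the subcomplex of faces with at most one negative vertex. It consists of the facet $\{e_1,\dots,e_5\}$ and its five neighbours, so it is a PL $4$-ball.

Let $B'$ be the union of the other $26$ facets. The closure of the complement of a PL $4$-ball in a PL $4$-sphere is a PL ball [RS, Chapter 3]. So $B'$ is a PL $4$-ball, with $\partial B'=\partial B=B\cap B'$. All ten vertices of $Q$ lie in $B\cap B'$.

The cone $w*B$ is a subcomplex of $\Sigma$:

- $\{w,e_1,\dots,e_5\}$ is one of the pyramids in $H_0$;
- $\{w,-e_i\}\cup\{e_j:j\ne i\}$ is a simplex of the bipyramid over $H_0\cap H_{-e_i}$.

Thus $\Omega=Q\cup(w*B)$ is a union of two PL $5$-balls along the boundary $4$-ball $B$. It is therefore a PL $5$-ball, and
$$\partial\Omega=B'\cup(w*\partial B).$$

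The six $5$-simplices of $w*B$ have vertex sums $2w$ and $2w-2e_i$. These sums are distinct modulo $6\mathbb Z^5$, so none of the six is a lattice translate of another. Hence distinct $D_5$-translates of $\Omega$ share no $5$-cell, and meet only along their boundaries.

The abstract cone $w*B'$ is a triangulated PL $5$-ball with the same boundary complex as $\Omega$. Replace every translate of $\Omega$ by the corresponding translate of $w*B'$. The identity on the boundary extends to a PL homeomorphism $|w*B'|\to\Omega$. Using this extension on all translates shows that the resulting space is equivariantly PL homeomorphic to $\mathbb R^5$.

We must check that the result is a simplicial complex, that is, that no vertex set occurs twice. The interior faces of $w*B'$ are the sets $\{w\}\cup\tau$, where $\tau$ is a face of $\partial Q$ with at least two negative vertices.

- *No such set is a simplex of $\Sigma$.* It contains a triple $\{w,-e_i,-e_j\}$. This triple has the same centroid as the triangle $\{e_k,e_l,e_m\}$ of $\Sigma$, where $\{i,j,k,l,m\}=\{1,\dots,5\}$. Distinct faces of $\Sigma$ have disjoint relative interiors, so the triple is not a face.
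- *No such set arises from two translates of $\Omega$.* Its unique vertex of largest coordinate sum is the cone point, which determines the translate.

Finally, each of these interior faces has at least three vertices, so no vertex or edge has been added. No vertex has been lost, because all vertices of $\Omega$ lie on $\partial\Omega$. ∎

## 4. Proof of Theorem 1

Define
$$\lambda(x)=\tfrac12(x_1+3x_2+5x_3-7x_4+9x_5).$$
This functional is integer-valued on $D_5$. Its absolute values at $e_1,\dots,e_5,w$ are $\frac12,\frac32,\dots,\frac{11}2$. Hence $1\le|\lambda(a)|\le10$ for all $a\in E$. Order $D_5$ by the value of $\lambda$, breaking ties lexicographically. Then
$$1\le\lambda(a)\le10\qquad\text{for all }a\in A(X_5)\setminus\{0\}.\tag{2}$$

Choose a homomorphism $\chi:D_5\to(\mathbb Z/2)^5$ with kernel $2D_5$ and with $\chi(2e_1)=(1,1,1,1,1)$. By Section 3, $\chi$ is injective on $A(X_5)$ and does not take the value $(1,1,1,1,1)$ there.

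Apply Lemma 5 five times, using in turn the five components of $\chi$, each pulled back to the current lattice. We obtain a lattice triangulation $X_{10}$ on
$$L_{10}=\{(x,y)\in D_5\times\mathbb Z^5:\ y\equiv\chi(x)\pmod2\},$$
with
$$A(X_{10})=\{(a,y)\in L_{10}:\ a\in A(X_5),\ y\in\{-1,0,1,2\}^5\}.$$
In this set $y$ determines $a$, and the corner $y=(-1,\dots,-1)$ does not occur.

Define a homomorphism $\varphi:L_{10}\to\mathbb Z$ by
$$\varphi(x,y)=1023\,\lambda(x)+y_1+4y_2+16y_3+64y_4+256y_5 .$$

**Lemma 7.** On $A(X_{10})$, the map $\varphi$ is injective modulo $1023$ and takes values in $[0,10912]$.

*Proof.* The map $y\mapsto\sum_i4^{i-1}y_i$ is a bijection from $\{-1,0,1,2\}^5$ onto $\{-341,\dots,682\}$. The missing corner corresponds to $-341$. The remaining values are $1023$ consecutive integers, which proves injectivity modulo $1023$.

If $a=0$, then $y\in\{0,2\}^5$, so $0\le\varphi(a,y)\le682$. Otherwise (2) gives $1023-340\le\varphi(a,y)\le10230+682$. ∎

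Suppose that a lattice triangulation $Y$ has a code $\psi$ of height $b$. Then
$$(u,u')\mapsto\varphi(u)+1023\,\psi(u')$$
is a code for $X_{10}\times Y$ of height $1023b+10912$. Indeed, on $A(X_{10})\times A(Y)$ its residue modulo $1023$ determines $u$, and its value then determines $u'$.

Start from the alcove triangulation of rank $j\ge0$ and apply this step $n$ times. The heights satisfy
$$b_0=2^j-1,\qquad b_{n+1}=1023\,b_n+10912 .$$
Since $b_{n+1}+11\le1023(b_n+11)$, Lemma 3 gives
$$v(10n+j)\le 2b_n+1<2\cdot1023^n\,(2^j+10).\tag{3}$$

For $0\le j\le9$ we have $2^j+10\le11\cdot1023^{j/10}$. Hence $v(d)<22\cdot1023^{d/10}$ for all $d\ge1$.

For $d\ge24$, take $n=1$ and $j=d-10\ge14$. The right side of (3) is then
$$2^{d+1}-2(2^j-10230)<2^{d+1}-1 .$$
This proves Theorem 1. ∎

For example, $v(24)\le33{,}541{,}443$, whereas $2^{25}-1=33{,}554{,}431$.

## 5. Proof of Theorem 2

We deduce Theorem 2 from the following statement about infinite complexes.

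**Proposition 8.** Let $X$ be a simplicial complex with vertex set $V$. Suppose that $p:V\to\mathbb R^d$ satisfies:

- **(a)** every bounded set has finite preimage under $p$;
- **(b)** for some $\ell>0$, we have $\|p(u)-p(v)\|_\infty\le\ell$ on all edges $uv$;
- **(c)** whenever $q:V\to\mathbb R^d$ and $q-p$ is bounded, some face $\sigma$ has $0\in\operatorname{conv}q(\sigma)$.

If every vertex has at most $\Delta$ neighbours, then $\Delta+1\ge2^{d/2}$.

*Proof of Theorem 2, assuming Proposition 8.* After scaling, represent the classes $a_i$ by integral simplicial cocycles. They define a $\mathbb Z^d$-cover $X$ of $K$ with vertex set $V(K)\times\mathbb Z^d$. An edge $uv$ lifts to the edges from $(u,z)$ to $(v,z+a(u,v))$, where $a=(a_1,\dots,a_d)$. Vertex degrees in $X$ are the same as in $K$.

The map $p(v,z)=z$ satisfies (a) and (b). Its affine extension descends to a map $|K|\to T^d$ that pulls the standard generators of $H^1(T^d)$ back to the $a_i$. Since the product of the $a_i$ is nonzero, some integral $d$-cycle of $K$ maps to $m[T^d]$ with $m\ne0$. Its lift $\zeta$ is a locally finite cycle of $X$, and $p_*\zeta$ has degree $m$ over $\mathbb R^d$.

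If $q-p$ is bounded, the straight-line homotopy between the affine extensions of $p$ and $q$ is proper. So $q_*\zeta$ also has degree $m$, and the image of the extension of $q$ contains $0$. This is (c), and Proposition 8 applies. ∎

*Proof of Proposition 8.* We construct random vertices $M,M'$ that are equal or adjacent and whose conditional entropy $H(M'\mid M)$ is at least $\frac d2\log2$, up to an arbitrarily small error. Logarithms are natural. Write $\gamma$ and $\Phi$ for the standard normal density and distribution function, and $\|\cdot\|_2$ for the $L^2$ norm of a random variable.

**Step 0: parameters.** Fix $\varepsilon>0$. Let $\theta(t)=\max(-R,\min(t,R))$, where $R$ is so large that $\|G-\theta(G)\|_2\le\varepsilon$ for a standard normal $G$. The function $h=\theta\circ\Phi^{-1}$ extends continuously to $[0,1]$. Put
$$\eta=\varepsilon/\ell,\qquad U=\{v\in V:\ \|p(v)\|_\infty\le R/\eta+\ell\}.$$
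By (a), $U$ is finite. Let $n$ be a large integer, to be specified in Step 3. The set $U$ does not depend on $n$.

**Step 1: the topological input.** Let $\mathcal P$ be the set of symmetric probability distributions on $U\times U$ that are supported on pairs of equal or adjacent vertices. We claim that for every $f:U\to[-R,R]^d$ there is $P\in\mathcal P$ with
$$\sum_{v}P(u,v)\big(f(v)-\eta p(v)\big)=0\qquad\text{for all }u\in U.\tag{4}$$

Extend $f$ by zero to $V$, and apply (c) to $q=p-f/\eta$. This gives a probability vector $\mu$, supported on a face, with $\sum_v\mu(v)(f(v)-\eta p(v))=0$. In particular $\|\sum_v\mu(v)p(v)\|_\infty\le R/\eta$, so (b) shows that $\mu$ is supported in $U$. Take $P(u,v)=\mu(u)\mu(v)$.

**Step 2: a fixed point.** Let $[n]=\{1,\dots,n\}$. A family $\mathbf P=(P_c)_{c\in[n]^d}$ of elements of $\mathcal P$ defines random variables $C,M,M'$: the vector $C$ is uniform on $[n]^d$, and given $C=c$ the pair $(M,M')$ has law $P_c$.

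Write $C_{<k}=(C_1,\dots,C_{k-1})$. Whenever $\Pr(M=v,\ C_{<k}=c_{<k})>0$, put
$$\begin{aligned}\alpha_k(v,c)&=\Pr(C_k<c_k\mid M=v,\ C_{<k}=c_{<k}),\\ \beta_k(v,c)&=\Pr(C_k=c_k\mid M=v,\ C_{<k}=c_{<k}).\end{aligned}$$

We claim that there are a family $\mathbf P$ and a map $g:U\times[n]^d\to[-R,R]^d$ such that:

- **(i)** for each $c$, the distribution $P_c$ satisfies (4) with $f=g(\cdot,c)$;
- **(ii)** $g_k(v,c)=\int_0^1h\big(\alpha_k(v,c)+s\beta_k(v,c)\big)\,ds$ whenever the right side is defined.

The pairs $(\mathbf P,g)$ form a compact convex subset of a finite-dimensional space. Assign to $(\mathbf P,g)$ the set of all $(\mathbf P^*,g^*)$ such that $\mathbf P^*$ satisfies (i) for $g$, and $g^*$ satisfies (ii) for $\mathbf P$. This set is convex, and it is nonempty by Step 1.

The correspondence has closed graph. Equation (4) is a closed condition. Each constraint in (ii) is imposed on an open set of families $\mathbf P$, and its right side is continuous on that set. Kakutani's theorem now gives a fixed point, which proves the claim. We fix such a pair from now on.

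**Step 3: two almost uncorrelated Gaussians.** Fix $k$. Let $\xi$ be uniform on $(0,1)$ and independent of $(C,M,M')$, and put $Y=C_k-1+\xi$. Let $\rho$ and $F$ be the conditional density and distribution function of $Y$ given $(M,C_{<k})$. Then
$$G=\Phi^{-1}(F(Y))$$
is standard normal and independent of $(M,C_{<k})$. Define $G'$ in the same way with $M'$ in place of $M$. Put $\Gamma=g_k(M,C)$ and $\Gamma'=g_k(M',C)$. The joint law of all these variables is symmetric under exchanging primed and unprimed ones.

We have $F(Y)=\alpha_k(M,C)+\xi\beta_k(M,C)$. So (ii) says that $\Gamma=\mathbb E[\theta(G)\mid M,C]$. Since $\theta$ is odd and $|\theta(t)|\le|t|$, it follows that
$$\mathbb E[\Gamma\mid M]=0,\qquad\|\Gamma\|_2\le1 .$$
Using first (i), and then these two facts and (b), we get
$$\mathbb E[\Gamma\Gamma']=\eta\,\mathbb E[\Gamma\,p_k(M')]=\eta\,\mathbb E\big[\Gamma\,(p_k(M')-p_k(M))\big]\le\eta\ell=\varepsilon.\tag{5}$$

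Next we compare $\Gamma$ with $G$. Since $C_k$ is uniform given $C_{<k}$,
$$\beta_k(v,c)\le\frac1{n\Pr(M=v\mid C_{<k}=c_{<k})}.$$
Averaging gives $\mathbb E\,\beta_k(M,C)\le|U|/n$. Moreover $|\theta(G)-\Gamma|\le\omega(\beta_k(M,C))$, where $\omega\le2R$ is the modulus of continuity of $h$. By Markov's inequality we can choose $n$, depending only on $\varepsilon$, $R$ and $|U|$, so that $\|\theta(G)-\Gamma\|_2\le\varepsilon$.

Thus $\|G-\Gamma\|_2=\|G'-\Gamma'\|_2\le2\varepsilon$. Since $GG'-\Gamma\Gamma'=(G-\Gamma)G'+\Gamma(G'-\Gamma')$, inequality (5) gives $\mathbb E[GG']\le5\varepsilon$. Therefore
$$\|G+G'\|_2^2\le2+10\varepsilon.\tag{6}$$

**Step 4: half a bit per coordinate.** Let $\rho_*$ and $F_*$ be the conditional density and distribution function of $Y$ given $W=(M,M',C_{<k})$. Then $Z=\Phi^{-1}(F_*(Y))$ is standard normal and independent of $W$. Consider the conditional mutual information
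$$I_k=I(C_k;M'\mid M,C_{<k})=\mathbb E\log\frac{\rho_*(Y)}{\rho(Y)}.$$

Fix a value of $W$ of positive probability. Both densities are step functions, and $\rho>0$ wherever $\rho_*>0$. Almost surely $G=T_W(Z)$, where
$$T_W=\Phi^{-1}\circ F\circ F_*^{-1}\circ\Phi$$
and $F_*^{-1}$ is the quantile function. The map $T_W$ is increasing, and it is smooth outside a finite set. By the chain rule,
$$T_W'(Z)=\frac{\rho(Y)}{\rho_*(Y)}\cdot\frac{\gamma(Z)}{\gamma(G)}.$$
Since $\mathbb EG^2=\mathbb EZ^2$, averaging also over $W$ gives $\mathbb E\log T_W'(Z)=-I_k$.

For an increasing function $T$ with $T(Z)\in L^2$, Gaussian integration by parts gives
$$\mathbb E[Z\,T(Z)]=\int\gamma\,dT\ \ge\ \mathbb E\,T'(Z),$$
because any jumps of $T$ contribute nonnegative terms. Apply this for each value of $W$, average, and use Jensen's inequality:
$$\mathbb E[ZG]\ \ge\ \mathbb E\,T_W'(Z)\ \ge\ e^{-I_k}.$$

Exchanging $M$ and $M'$ leaves $Z$ unchanged, so $\mathbb E[ZG']=\mathbb E[ZG]$. The Cauchy–Schwarz inequality and (6) now give
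$$2e^{-I_k}\le\mathbb E[Z(G+G')]\le\sqrt{2+10\varepsilon}.$$
Hence $I_k\ge\frac12\log\frac{2}{1+5\varepsilon}$ for every $k$.

**Step 5: summation.** Given $M$, the vertex $M'$ takes at most $\Delta+1$ values. By the chain rule for mutual information,
$$\log(\Delta+1)\ \ge\ H(M'\mid M)\ \ge\ I(C;M'\mid M)=\sum_{k=1}^dI_k\ \ge\ \frac d2\log\frac2{1+5\varepsilon}.$$
Letting $\varepsilon\to0$ completes the proof. ∎

Proposition 8 also improves the bound $\exp(\Omega(\sqrt d))$ of [F+] for many other aspherical manifolds.

**Corollary 9.** Every triangulation of a closed Riemannian $d$-manifold of nonpositive sectional curvature has at least $2^{d/2}$ vertices.

*Proof.* Lift the triangulation to the universal cover of a component. By the Cartan–Hadamard theorem, the inverse of an exponential map is a $1$-Lipschitz homeomorphism from this cover onto $\mathbb R^d$. Its restriction $p$ to the vertices satisfies (a) and (b).

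If $q-p$ is bounded, the affine extension of $q$, viewed as a self-map of $\mathbb R^d$, moves points by a bounded distance. It therefore has a zero by Brouwer's theorem. So (c) holds, and Proposition 8 applies. ∎
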